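\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\til}{\widetilde}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Partial data for elastic systems in two dimensions]
{Inverse Boundary Problems with Partial Data for Elastic Systems in Two Dimensions}
\author{Claude}
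\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Cauchy data on an arbitrary open part of the boundary, at a single
frequency, identify a two dimensional isotropic elastic body: both Lam\'e
parameters, the density if the frequency is not zero, and the inaccessible part
of the boundary. The shear modulus is $C^{1,1}$, the other coefficients need not
be continuous, and nothing is assumed small. We also identify from partial data
the viscosity in the Stokes system and the two coefficients of a thin plate.
The equations are rewritten as a first order $\dbar,\pl$ system, which is
conjugated by holomorphic phases converging almost everywhere to a step function.
\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns the recovery of a two dimensional isotropic medium from
measurements made on an arbitrarily small piece of its boundary. We build on the
treatment of first order systems by Albin, Guillarmou, Tzou and Uhlmann
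\cite{AGTU}, and prove that such measurements determine:\\
1) the Lam\'e parameters and the shape of an elastic body, as well as its density
when the frequency is not zero,\\
2) the viscosity of a Stokes fluid and the region that it fills,\\
3) the bending stiffness and the Poisson ratio of a simply connected thin plate.

\subsection{The Lam\'e and Stokes systems}
Let $\Omega\subset\rr^2$ be a bounded connected Lipschitz domain. For a
displacement $\bu:\Omega\to\cc^2$, let $e(\bu)$ be the symmetric part of
$\nabla\bu$, and $e^0(\bu)$ the trace free part of $e(\bu)$. The Lam\'e system
at frequency $\omega\geq0$ is
\begin{equation}\label{lame}
\dv\big(2\mu\, e(\bu)+\lambda(\dv\bu)\Id\big)+\omega^2\rho\,\bu=0 .
\end{equation}
The coefficients are real, and we assume that
\begin{equation}\label{reg}
\mu\in C^{1,1}(\overline\Omega),\quad \min\mu>0,\qquad
\kappa:=\frac1{\lambda+\mu}\in L^\infty(\Omega),\quad\kappa\geq0,\qquad
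q:=\omega^2\rho\in L^\infty(\Omega).
\end{equation}
With $p=(\lambda+\mu)\dv\bu$, the system reads
\[
\dv\big(2\mu\, e^0(\bu)+p\,\Id\big)+q\bu=0,\qquad \dv\bu=\kappa p,
\]
and we always understand it in this way. The value $\kappa=0$, that is
$\lambda=\infty$, is then allowed and describes incompressible material.
For $\kappa\equiv0$ and $q\equiv0$ we get the Stokes system with viscosity $\mu$.
The associated form on pairs $X=(\bu,p)\in H^1(\Omega,\cc^2)\times L^2(\Omega)$ is
\begin{equation}\label{form}
\mc E(X,X')=\int_\Omega 2\mu\,e^0(\bu):e^0(\bu')+p\dv\bu'+p'\dv\bu
-\kappa pp'-q\,\bu\cdot\bu' .
\end{equation}
All products and pairings in this paper are complex bilinear.

The accessible boundary is $\Gamma=\pl\Omega\cap N\neq\emptyset$, with
$N\subset\rr^2$ open. The body is clamped on a measurable set
$\Gamma_D\subset\pl\Omega\setminus\Gamma$ and is free of traction on the rest of
$\pl\Omega\setminus\Gamma$. Precisely, let $\mc X$ be the space of pairs with
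$\bu=0$ on $\Gamma_D$, and $\mc X^0$ the subspace where also $\bu=0$ on $\Gamma$.
A \emph{state} is a pair $X\in\mc X$ such that $\mc E(X,\cdot)=0$ on $\mc X^0$.
Its traction on $\Gamma$ is the functional $t_X:\bu'\mapsto\mc E(X,(\bu',0))$ on
$C_c^\infty(N,\cc^2)$. The partial Cauchy data space is
\[
\mc C:=\{(\bu|_\Gamma,t_X);\ X=(\bu,p)\text{ is a state and }\bu|_\Gamma
\text{ has compact support in }\Gamma\}.
\]
When $\Gamma_D=\pl\Omega\setminus\Gamma$ and the Dirichlet problem is well posed,
this is the graph of the usual local Dirichlet-to-Neumann map.

\begin{theorem}\label{main}
Let $\Omega_1,\Omega_2\subset\rr^2$ be bounded connected Lipschitz domains, and
$N$ an open set with $\Omega_1\cap N=\Omega_2\cap N$ and
$\Gamma:=\pl\Omega_j\cap N\neq\emptyset$. Fix $\omega\geq0$, let
$(\lambda_j,\mu_j,\rho_j)$ satisfy \eqref{reg} on $\Omega_j$, and let the clamped
sets $\Gamma_{D,j}\subset\pl\Omega_j\setminus\Gamma$ be arbitrary.
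If $\mc C_1=\mc C_2$, then $\Omega_1=\Omega_2$ and, almost everywhere,
\[
\mu_1=\mu_2,\qquad\lambda_1=\lambda_2,\qquad\omega^2\rho_1=\omega^2\rho_2 .
\]
\end{theorem}

The domains may have holes, so unknown cavities and fixed rigid inclusions are
recovered together with the unknown medium around them. The coefficients are not
assumed known on $\Gamma$, and $\omega$ may be an eigenfrequency.

\subsection{Thin plates}
A Kirchhoff--Love plate with bending stiffness $d$ and Poisson ratio $\nu$ obeys
$\dv\dv\big(d(1-\nu)\nabla^2w+d\nu(\Delta w)\Id\big)=0$. The quadratic form of its
Dirichlet-to-Neumann map is, for real $w\in H^2(\Omega)$,
\[
\mc Q(w):=\min_{w'-w\in H_0^2(\Omega)}\int_\Omega
d\big((1-\nu)|\nabla^2w'|^2+\nu(\Delta w')^2\big).
\]

\begin{theorem}\label{plate}
Let $\Omega$ be a bounded simply connected Lipschitz domain and
$\Gamma\subsetneq\pl\Omega$ a non-empty open arc. For $j=1,2$, assume that
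$d_j(1-\nu_j)$ is $C^{1,1}$ and positive on $\overline\Omega$, and that
$d_j(1+\nu_j)\in L^\infty(\Omega)$ is non-negative. If $\mc Q_1(w)=\mc Q_2(w)$
whenever $(w,\nabla w)|_{\pl\Omega}$ has compact support in $\Gamma$, then
$d_1=d_2$ and $\nu_1=\nu_2$ almost everywhere.
\end{theorem}

\subsection{First order systems in domains of $\cc$}
Both theorems are deduced from a result on the systems of \cite[Section 4]{AGTU}.
Write $z=x_1+ix_2$, $\pl=\frac12(\pl_1-i\pl_2)$ and $\dbar=\frac12(\pl_1+i\pl_2)$.
On a connected open set $M\subset\cc$ we consider
\begin{equation}\label{system}
P=D-V,\qquad D=\begin{pmatrix}\dbar&0\\0&\pl\end{pmatrix},\qquad
V=\begin{pmatrix}A&Q^+\\Q^-&B\end{pmatrix}\in L^\infty_\loc(M),
\end{equation}
acting on functions $U=(a,b)$ with values in $\cc^m\oplus\cc^n$.
By a \emph{Green operator} for $P$ we mean a continuous linear map
$R:L^2_c(M)\to H^1_\loc(M)$ such that $PRf=f$ for $f\in L^2_c(M)$ and $RPU=U$ for
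$U\in H^1_c(M)$. The subscript $c$ stands for compact support. Nothing is required
of $Rf$ near $\pl M$.

\begin{theorem}\label{firstorder}
Let $R_1,R_2$ be Green operators for two systems $P_j=D-V_j$ as in \eqref{system},
and let $O\subset M$ be a non-empty open set. Assume that $R_1f=R_2f$ on $O$ for
all $f\in L^2_c(O)$. Then there are invertible matrix functions
$F,G\in W^{1,4}_\loc(M)$, equal to $\Id$ on $O$, such that
\begin{equation}\label{gauge}
\dbar F=A_2F-FA_1,\quad \pl G=B_2G-GB_1,\quad Q_2^+G=FQ_1^+,\quad Q_2^-F=GQ_1^- .
\end{equation}
Moreover $R_2f=\diag(F,G)R_1f$ on $M$ for all $f\in C_c^\infty(O)$.
\end{theorem}

We take from \cite{AGTU} the overall plan: pass to a system \eqref{system},
identify it up to a block diagonal gauge, and use the structure of the original
equation to control that gauge. We also take its main mechanism, which goes back to
Bukhgeim \cite{Bu} and Guillarmou--Tzou \cite{GTgafa}. If $\Phi$ is holomorphic,
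conjugation by $\diag(e^\Phi,e^{\overline\Phi})$ leaves $D$, $A$, $B$ unchanged
and multiplies $Q^\pm$ by functions of modulus one, however large $\Phi$ is.

In those papers $\Phi$ is a large multiple of a Morse function, and one concludes
by stationary phase. Here we use Runge's theorem to make $\Phi$ converge almost
everywhere to a multiple of the indicator function of a disc. Such phases can be
cut off near $\pl M$ with a small error, so the boundary conditions play no role,
and the limit requires no smoothness of $V$. We do not know of an earlier use of
these phases.

\subsection{State of the art}
For the Schr\"odinger equation in a planar domain, identification of the potential
from full data is due to Bukhgeim \cite{Bu}; potentials in $L^p$, $p>1$, have
recently been treated by C\^arstea--Wang \cite{CW} and Feizmohammadi \cite{Fe}.
Data on an arbitrary part of the boundary were handled by
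Imanuvilov--Uhlmann--Yamamoto \cite{IUY}, by Guillarmou--Tzou \cite{GTduke} on
Riemann surfaces, and by Imanuvilov--Yamamoto \cite{IYsys} for systems whose
principal part is the Laplacian. For \eqref{system}, the relations \eqref{gauge}
were obtained in \cite{AGTU} from full Cauchy data, for more regular $V$.

For static planar elasticity, Akamatsu--Nakamura--Steinberg \cite{ANS} recovered
the Lam\'e parameters at the boundary, and Nakamura--Uhlmann \cite{NU2d} proved
uniqueness for parameters close to constants. Global uniqueness was proved by
Imanuvilov--Yamamoto \cite{IYfull}, with data on the whole boundary and
sufficiently smooth parameters. The partial data result known to us \cite{IYconst}
requires $\mu$ to be constant. For planar fluids, the viscosity was identified from
full data in \cite{IYfull} and by Lai--Uhlmann--Wang \cite{LUW}. The latter paper
is the closest to ours in method, since it too passes to a first order system and
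appeals to \cite{AGTU}. The inverse problem for plates, and its relation with
planar elasticity, were studied by Ikehata \cite{Ik1,Ik2}. For cavities in a known
elastic medium, see Morassi--Rosset \cite{MR}.

In dimension three, uniqueness from full data for $\mu$ close to a constant is due
to Nakamura--Uhlmann \cite{NU3d} and Eskin--Ralston \cite{ER}. This restriction is
removed, for smooth parameters, in the recent preprints \cite{OA,DD}. Partial data
with constant $\mu$ are treated in \cite{IUYlame}. For the recovery of the density
from local measurements, see \cite{JWY}.

To our knowledge, Theorem \ref{main} is the first uniqueness result with partial
data in the plane for a general variable shear modulus or viscosity. Even for full
data on a known domain, it goes beyond \cite{IYfull} in allowing measurable
$\lambda$ and in recovering three coefficients from one frequency.

\medskip
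Section \ref{sec:red} turns the Lam\'e system into a system \eqref{system} with
$m=n=2$. Theorem \ref{firstorder} is proved in Section \ref{sec:first}. We deduce
Theorem \ref{main} in Section \ref{sec:second} and Theorem \ref{plate} in Section
\ref{sec:plate}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Lam\'e system and $\dbar$ operators}\label{sec:red}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In order to treat plates at the same time, we add from now on to \eqref{form}
the term
\begin{equation}\label{rot}
\int_\Omega\gamma\,\rot\bu\,\rot\bu',\qquad \rot\bu=\pl_1u^2-\pl_2u^1,
\qquad 0\leq\gamma\in L^\infty(\Omega),
\end{equation}
where $\bu=(u^1,u^2)$. The sum is still denoted by $\mc E$, and states and Cauchy
data are defined as before. In this section $q$ may be complex valued.

As in the classical complex formulation of plane elasticity, set $u=u^1+iu^2$ and
$v=u^1-iu^2$. These are independent, since $\bu$ is complex. One has
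\begin{gather*}
\dv\bu=\pl u+\dbar v,\qquad i\rot\bu=\pl u-\dbar v,\\
e^0(\bu):e^0(\bu')=\dbar u\,\pl v'+\pl v\,\dbar u',\qquad
2\,\bu\cdot\bu'=uv'+vu'.
\end{gather*}
Write $\mu_z=\pl\mu$ and $\mu_{\bar z}=\dbar\mu$. The derivatives $\dbar u$ and
$\pl v$ can be eliminated from the equations by
\[
\pl(\mu\dbar u)=\dbar(\mu\pl u+\mu_zu)-\mu_{\bar z}\pl u-\mu_{z\bar z}u
\]
and the analogous identity for $\dbar(\mu\pl v)$. Both hold for $\mu\in C^{1,1}$
and $u,v\in H^1_\loc$. Thus, for $X'$ smooth and compactly supported in $\Omega$,
\begin{equation}\label{complexform}
\begin{split}
\mc E(X,X')={}&-2\langle\dbar W-\mu_{\bar z}\xi-su,v'\rangle
-2\langle\pl Z-\mu_z\eta-sv,u'\rangle\\
&+\langle\xi+\eta-\kappa p,p'\rangle,
\end{split}
\end{equation}
where $\xi=\pl u$, $\eta=\dbar v$, $s=\mu_{z\bar z}-q/4$, and
\begin{equation}\label{WZ}
W=\mu_zu+\mu\xi+\tfrac12\big(p+\gamma(\xi-\eta)\big),\qquad
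Z=\mu_{\bar z}v+\mu\eta+\tfrac12\big(p-\gamma(\xi-\eta)\big).
\end{equation}

For fixed $u,v$, formula \eqref{WZ} maps the plane
$\{(\xi,\eta,p);\ \xi+\eta=\kappa p\}$ bijectively onto $\cc^2$. Adding and
subtracting the two equations, we find the inverse
\begin{equation}\label{inverse}
\xi=\alpha\widehat W+\beta\widehat Z,\qquad
\eta=\beta\widehat W+\alpha\widehat Z,\qquad
p=\frac{\widehat W+\widehat Z}{1+\kappa\mu},
\end{equation}
where $\widehat W=W-\mu_zu$, $\widehat Z=Z-\mu_{\bar z}v$, and $\alpha,\beta$ are
defined by
\begin{equation}\label{alphabeta}
\alpha+\beta=\frac{\kappa}{1+\kappa\mu},\qquad\alpha-\beta=\frac1{\mu+\gamma}.
\end{equation}
The homogeneous equations therefore become
\[
\dbar v=\eta,\qquad\dbar W=\mu_{\bar z}\xi+su,\qquad
\pl u=\xi,\qquad\pl Z=\mu_z\eta+sv,
\]
with $\xi,\eta$ given by \eqref{inverse}. This is the system $(D-V)U=0$ for
$U=(a,b)$, $a=(v,W)$, $b=(u,Z)$, where
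\begin{equation}\label{AQ}
A=\begin{pmatrix}-\alpha\mu_{\bar z}&\beta\\
-\beta\mu_{\bar z}^2&\alpha\mu_{\bar z}\end{pmatrix},\qquad
Q^+=\begin{pmatrix}-\beta\mu_z&\alpha\\
s-\alpha\mu_z\mu_{\bar z}&\beta\mu_{\bar z}\end{pmatrix},
\end{equation}
and $B,Q^-$ are obtained from $A,Q^+$ by exchanging $\mu_z$ and $\mu_{\bar z}$.
No derivative of $\kappa$, $\gamma$ or $q$ occurs, so $V\in L^\infty(\Omega)$.

We also need the correspondence with sources. For
$f=(f_1,\dots,f_4)\in L^2_c(\Omega,\cc^4)$, let
$g_1=\mu f_1+\frac\gamma2(f_1-f_3)$, $g_3=\mu f_3+\frac\gamma2(f_3-f_1)$ and
\[
\ell_f(X')=\int_\Omega2g_3\dbar v'+2g_1\pl u'-2(f_2-\mu_{\bar z}f_3)v'
-2(f_4-\mu_zf_1)u'+(f_1+f_3)p'.
\]

\begin{lemma}\label{reduction}
Fix $f\in L^2_c(\Omega,\cc^4)$. To $X=(\bu,p)$ associate $U=(v,W,u,Z)$ by
\eqref{WZ}, with $\xi=\pl u-f_3$ and $\eta=\dbar v-f_1$. This is a bijection from
the pairs $X\in H^1_\loc\times L^2_\loc$ which satisfy $\mc E(X,\cdot)=\ell_f$ on
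test functions, onto the solutions $U\in H^1_\loc$ of $(D-V)U=f$. In the inverse
map, $p$ is given by \eqref{inverse}.
\end{lemma}
\begin{proof}
The new choice of $\xi,\eta$ changes $W$ by $-g_3$ and $Z$ by $-g_1$. By
\eqref{complexform}, the equation $\mc E(X,\cdot)=\ell_f$ is then equivalent to
\begin{equation}\label{three}
\dbar W-\mu_{\bar z}\xi-su=f_2,\qquad\pl Z-\mu_z\eta-sv=f_4,\qquad
\xi+\eta=\kappa p .
\end{equation}
If \eqref{three} holds, so does \eqref{inverse}, and we get $(D-V)U=f$. Since
$W,Z,\dbar W,\pl Z\in L^2_\loc$, we have $U\in H^1_\loc$. Conversely, given a
solution $U$, define $\xi,\eta,p$ by \eqref{inverse}. Then \eqref{WZ} and the last
equation of \eqref{three} hold. The first and third rows of the system say that
$\eta=\dbar v-f_1$ and $\xi=\pl u-f_3$, and the other two rows complete
\eqref{three}.
\end{proof}

We shall use the inequalities of Korn and Ne\v{c}as on a bounded Lipschitz domain
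\cite[Ch.~IV]{BF},
\[
\|\bu\|_{H^1}\leq C(\|e(\bu)\|_{L^2}+\|\bu\|_{L^2}),\qquad
\|p\|_{L^2}\leq C(\|\nabla p\|_{H^{-1}}+\|p\|_{H^{-1}}).
\]
The norm of a pair in $H^1\times L^2$ is denoted by $\|X\|$.

\begin{lemma}\label{fredholm}
Let $\mc Y$ be the space of pairs whose displacement vanishes on a given
measurable subset of $\pl\Omega$. The map $X\mapsto\mc E(X,\cdot)$ from $\mc Y$ to
its dual has a finite dimensional kernel, and its range is the annihilator of this
kernel.
\end{lemma}
\begin{proof}
Let $\ell=\mc E(X,\cdot)$. The real part of $\ell(\bar\bu,-\bar p)$ gives
\[
\int_\Omega2\mu|e^0(\bu)|^2+\kappa|p|^2\leq\|\ell\|\,\|X\|+C\|\bu\|_{L^2}^2 .
\]
Testing with $(0,p')$ gives $\|\dv\bu-\kappa p\|_{L^2}\leq\|\ell\|$. Testing with
$(\bu',0)$, $\bu'\in H^1_0$, gives
$\|\nabla p\|_{H^{-1}}\leq C(\|\ell\|+\|\bu\|_{H^1})$. As $\kappa$ is bounded, the
inequalities of Korn and Ne\v{c}as yield
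\[
\|X\|\leq C(\|\ell\|+\|\bu\|_{L^2}+\|p\|_{H^{-1}}).
\]
The embedding of $H^1\times L^2$ in $L^2\times H^{-1}$ is compact, so the kernel is
finite dimensional and the range is closed. The symmetry of $\mc E$ identifies the
range.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Identification for first order systems}\label{sec:first}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section contains the proof of Theorem \ref{firstorder}. After recalling some
classical facts in \S\ref{sec:local}, we show in \S\ref{sec:cgo} that the data on
$O$ determine a bilinear expression in the solutions throughout $M$. The gauge is
read off from this expression in \S\ref{sec:gauge}.

\subsection{Unique continuation and approximation}\label{sec:local}
Part (iii) of the next lemma is the similarity principle of Carleman, Bers and
Vekua. It comes from a local holomorphic trivialization.

\begin{lemma}\label{local}
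Let $P$ be as in \eqref{system}.

{\rm(i)} If $U\in L^2_\loc$ and $PU\in L^r_\loc$ with $r\in\{2,4\}$, then
$U\in W^{1,r}_\loc$, with the corresponding interior estimate. In particular,
solutions of $PU=0$ which converge in $L^2_\loc$ converge in $H^1_\loc$ and locally
uniformly.

{\rm(ii)} Near each point of $M$ there is an invertible matrix function
$\Theta\in W^{1,4}$ with $P\Theta=0$.

{\rm(iii)} Let $g\in H^1_\loc(M)$ be vector valued, with $|\dbar g|\leq C_K|g|$
almost everywhere on each compact set $K\subset M$. If $g$ vanishes on a non-empty
open set, then $g=0$. The same conclusion holds for solutions of $PU=0$.
\end{lemma}
\begin{proof}
Part (i) follows from the ellipticity of $D$ and the embeddings
$H^1_\loc\subset L^4_\loc$ and $W^{1,4}_\loc\subset C^0$. On a disc of radius
$\delta$, the convolution $D^{-1}$ with $\diag(1/\pi z,1/\pi\bar z)$ has norm
$\mc O(\delta)$ on $L^\infty$. For small $\delta$, a Neumann series solves
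$\Theta=\Id+D^{-1}(V\Theta)$ with $\Theta$ uniformly close to $\Id$. With (i), this
proves (ii).

In (iii), write $\dbar g=A'g$, where $A'=(\dbar g)g^*/|g|^2$ if $g\neq0$ and $A'=0$
otherwise. Let $\Theta$ be given by (ii) for $\dbar-A'$. Then $\Theta^{-1}g$ is
holomorphic, so the interior of the zero set of $g$ is closed in $M$. For a solution
$U=(a,b)$, take $g=(a,\bar b)$.
\end{proof}

Let $R$ be a Green operator for $P$. Define $R^t:L^2_c\to L^2_\loc$ by
$\int R^tg\cdot f=\int g\cdot Rf$, and let $P^t=-D-V^t$. Transposing $RP=\Id$ gives
$P^tR^tg=g$, so $R^t$ maps continuously into $H^1_\loc$. Transposing $PR=\Id$ gives
$R^tP^t=\Id$ on $H^1_c$. Hence $-R^t$ is a Green operator for $D+V^t$, and what we
prove for $R$ applies also to $R^t$. The following is the duality argument of Lax
and Malgrange.

\begin{lemma}\label{runge}
Let $K\subset M$ be compact with $M\setminus K$ connected, and let
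$O'\subset M\setminus K$ be open and non-empty. Every solution of $PU=0$ in a
neighbourhood of $K$ is a limit in $L^2(K)$ of functions $Rf$ with
$f\in C_c^\infty(O')$. Consequently, for any $z_0\in M$ and any non-empty open
$O\subset M$,
\begin{equation}\label{span}
\{(Rf)(z_0);\ f\in C_c^\infty(O)\}=\cc^m\oplus\cc^n .
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $g\in L^2(K)$ annihilates all these $Rf$. Then $U'=R^tg$ vanishes on
$O'$, hence on $M\setminus K$ by Lemma \ref{local}(iii). So $U'\in H^1$ is supported
in $K$, and $\int g\cdot U=\int P^tU'\cdot U=0$. The first claim follows from the
Hahn--Banach theorem.

For \eqref{span}, take for $K$ a small closed disc centred at $z_0$, let
$O'=O\setminus K$, and approximate the columns of the matrix $\Theta$ of Lemma
\ref{local}(ii). By Lemma \ref{local}(i), the values at $z_0$ converge.
\end{proof}

\subsection{Complex geometric optics with step phases}\label{sec:cgo}
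Assume now the hypotheses of Theorem \ref{firstorder}. For $f,f'\in C_c^\infty(O)$
we write
\[
(a_j,b_j)=R_jf,\qquad(a_j',b_j')=R_j^tf' .
\]
These functions belong to $W^{1,4}_\loc(M)$. On $O$ they do not depend on $j$, by
the hypothesis and its transpose.

\begin{prop}\label{internal}
Almost everywhere in $M$,
\[
a_1'\cdot Q_1^+b_1-b_1'\cdot Q_1^-a_1=a_2'\cdot Q_2^+b_2-b_2'\cdot Q_2^-a_2 .
\]
\end{prop}
\begin{proof}
Let $\dd\Subset M$ be an open disc. We shall show that the data on $O$ remain equal
when $Q_j^\pm$ is multiplied on $\dd$ by $e^{\mp i\theta}$, for small real $\theta$,
and then differentiate in $\theta$.

\emph{Step 1: the phases.}
Fix $z_*\in O$. Let $K$ be the union of $\pl\dd$ and a polygonal path in $M$ from
$\pl\dd$ to $z_*$. This set is compact and connected, and has measure zero. The
function $\frac{i\theta}2 1_\dd$ is locally constant, hence holomorphic, on
$\cc\setminus K$.

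Runge's theorem \cite[Th.~13.9]{Ru} states that a holomorphic function on an open
set, connected or not, is a locally uniform limit of rational functions with poles
in any prescribed set that meets each component of the complement in the Riemann
sphere. Here these components are $K$ and $\{\infty\}$. So there are functions
$\Phi_k$, holomorphic on $\cc\setminus\{z_*\}$, such that
\[
\Phi_k\longrightarrow\tfrac{i\theta}2 1_\dd\quad
\text{locally uniformly on }\cc\setminus K .
\]
We have no bound on $\Phi_k$ near $K$, and none will be needed.

Choose $\chi\in C_c^\infty(M)$ equal to $1$ near $\overline\dd\cup K$. Choose
$\chi_k\in C_c^\infty(O)$ equal to $1$ near $z_*$, with supports contained in the
interior of $\{\chi=1\}$ and shrinking to $z_*$. Put
\[
\Psi_k=\chi(1-\chi_k)\Phi_k\in C_c^\infty(M),\qquad\psi_k=\mathrm{Im}\,\Psi_k,
\qquad E_k=\begin{pmatrix}e^{\Psi_k}&0\\0&e^{\overline{\Psi_k}}\end{pmatrix}.
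\]
Since $\dbar\Psi_k=\Phi_k\dbar\chi-\Phi_k\dbar\chi_k$, we have
\begin{equation}\label{conj}
E_k^{-1}P_jE_k=P_j+T_{j,k}+S_k,
\end{equation}
where
\[
T_{j,k}=\begin{pmatrix}\Phi_k\dbar\chi&(1-e^{-2i\psi_k})Q_j^+\\
(1-e^{2i\psi_k})Q_j^-&\overline{\Phi_k\dbar\chi}\end{pmatrix},\qquad
S_k=-\begin{pmatrix}\Phi_k\dbar\chi_k&0\\
0&\overline{\Phi_k\dbar\chi_k}\end{pmatrix}.
\]
The term $S_k$ may be large, but it is smooth, supported in $O$ and independent of
$j$. On $\supp\nabla\chi$, the functions $\Phi_k$ tend to $0$ uniformly. Hence the
$T_{j,k}$ are uniformly bounded. They are supported in the compact set
$L=\supp\chi\cup\supp f$, and they converge almost everywhere, thus in $L^4$, to
\[
T_j^\theta=1_\dd\begin{pmatrix}0&(1-e^{-i\theta})Q_j^+\\
(1-e^{i\theta})Q_j^-&0\end{pmatrix}.
\]

\emph{Step 2: the amplitudes.}
Let $\mc B_j=R_j(L^2_c(M))$. Then $P_j:\mc B_j\to L^2_c(M)$ is bijective with inverse
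$R_j$, and $H^1_c(M)\subset\mc B_j$. As $E_k^{\pm1}-\Id$ is smooth with compact
support, multiplication by $E_k^{\pm1}$ preserves $\mc B_j$.

The operator $R_j$ is bounded from $L^2(L)$ to $L^4(L)$. By H\"older's inequality,
$T_{j,k}R_j\to T_j^\theta R_j$ in operator norm on $L^2(L)$, and
$\|T_j^\theta R_j\|\leq C|\theta|$ with $C$ independent of $\theta$. Fix $\theta$
with $C|\theta|<1/2$ and let $k$ be large. If $U\in\mc B_j$ solves
\begin{equation}\label{amplitude}
(P_j+T_{j,k})U=f,
\end{equation}
then $P_jU$ is supported in $L$. It follows that \eqref{amplitude} has exactly one
solution in $\mc B_j$, namely $U_{j,k}=R_j(\Id+T_{j,k}R_j)^{-1}f$.

\emph{Step 3: the amplitudes agree on $O$.}
By \eqref{conj}, the complex geometric optics solution $E_kU_{1,k}\in\mc B_1$
satisfies
\[
P_1(E_kU_{1,k})=g,\qquad g:=E_k(f+S_kU_{1,k})\in L^2_c(O).
\]
Thus $E_kU_{1,k}=R_1g$. Set $U=E_k^{-1}R_2g\in\mc B_2$. By hypothesis
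$U=U_{1,k}$ on $O$, and therefore $S_kU=S_kU_{1,k}$. Using \eqref{conj} for $j=2$,
\[
(P_2+T_{2,k})U=E_k^{-1}g-S_kU=f .
\]
The uniqueness in Step 2 gives $U=U_{2,k}$. Hence $U_{1,k}=U_{2,k}$ on $O$.

\emph{Step 4: the limit.}
Letting $k\to\infty$, we find that
\[
\int_M f'\cdot R_j(\Id+T_j^\theta R_j)^{-1}f
\]
is independent of $j$ for all small real $\theta$. Its derivative at $\theta=0$ is
\[
-i\int_\dd\big(a_j'\cdot Q_j^+b_j-b_j'\cdot Q_j^-a_j\big).
\]
Since $\dd\Subset M$ is arbitrary, Lebesgue's differentiation theorem ends the proof.
\end{proof}

\subsection{Identifying the system up to gauge}\label{sec:gauge}

\begin{proof}[Proof of Theorem \ref{firstorder}]
Outside the supports of $f$ and $f'$, the equations $P_j(a_j,b_j)=0$ and
$P_j^t(a_j',b_j')=0$ give
\[
\dbar(a_j\cdot a_j')=a_j'\cdot Q_j^+b_j-b_j'\cdot Q_j^-a_j=-\pl(b_j\cdot b_j').
\]
By Proposition \ref{internal}, the function $a_1\cdot a_1'-a_2\cdot a_2'$ is
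holomorphic outside these supports. It vanishes on $O$, which contains them, so it
is holomorphic on $M$ and identically zero. In the same way
$b_1\cdot b_1'-b_2\cdot b_2'$ is antiholomorphic and vanishes. Thus
\begin{equation}\label{currents}
a_1\cdot a_1'=a_2\cdot a_2',\qquad b_1\cdot b_1'=b_2\cdot b_2'\qquad\text{on }M,
\end{equation}
for all $f,f'\in C_c^\infty(O)$.

Fix $z\in M$. By \eqref{span}, the linear maps $f\mapsto a_j(z)$ and
$f'\mapsto a_j'(z)$ are onto $\cc^m$. Then \eqref{currents} shows that $a_1(z)=0$ if
and only if $a_2(z)=0$. Hence there is a unique invertible matrix $F(z)$ with
$a_2(z)=F(z)a_1(z)$ for all $f$. Likewise $b_2(z)=G(z)b_1(z)$. The matrix
$H=\diag(F,G)$ satisfies $R_2f=HR_1f$, and $H=\Id$ on $O$.

Near a given point, \eqref{span} provides $m+n$ sources $f$ for which the $R_1f$ are
the columns of an invertible $W^{1,4}$ matrix. It follows that $H\in W^{1,4}_\loc$.
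Finally $P_2HR_1f=f=Hf=HP_1R_1f$, which means that
\[
\big(\diag(\dbar F,\pl G)+HV_1-V_2H\big)R_1f=0 .
\]
With the same $m+n$ sources, we see that the matrix in parentheses vanishes almost
everywhere. This is \eqref{gauge}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The elastic case}\label{sec:second}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove the following statement. Theorem \ref{main} is the case
$\gamma_1=\gamma_2=0$.

\begin{theorem}\label{general}
Let $\Omega_j$, $N$ and $\Gamma_{D,j}$ be as in Theorem \ref{main}. Let the real
coefficients $(\mu_j,\kappa_j,\gamma_j,q_j)$ satisfy \eqref{reg} and \eqref{rot},
with either $\gamma_1=\gamma_2=0$ or $\kappa_1=\kappa_2=0$. If $\mc C_1=\mc C_2$,
then $\Omega_1=\Omega_2$ and
$(\mu_1,\kappa_1,\gamma_1,q_1)=(\mu_2,\kappa_2,\gamma_2,q_2)$ almost everywhere.
\end{theorem}

If we shrink $N$ and add the discarded part of $\Gamma$ to the clamped sets, the
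spaces $\mc X_j^0$ do not change and the Cauchy data spaces remain equal. After a
rigid motion, we may therefore assume that $N$ is a rectangle and that
\[
N^+:=\Omega_j\cap N=\{x\in N;\ x_2>\varphi(x_1)\},
\]
where $\varphi$ is Lipschitz and its graph stays away from the top and bottom of $N$.

\subsection{Determination at the boundary}
The unknowns $W,Z$ involve $\mu$ and $\nabla\mu$, so we first recover these on
$\Gamma$. We use singular solutions, in the manner of Alessandrini \cite{Al},
choosing fields on which $\kappa$ and $\gamma$ have no effect. For $\zeta\in\cc$ let
\[
\bh=\nabla^\perp\mathrm{Re}\,(z-\zeta)^{-2},\qquad
\nabla^\perp=(-\pl_2,\pl_1),\qquad r=|z-\zeta|.
\]
Away from $\zeta$ one has
\begin{equation}\label{h}
\begin{gathered}
\dv\bh=\rot\bh=0,\qquad\dv\big(\mu\,e^0(\bh)\big)=e^0(\bh)\nabla\mu,\\
|\bh|=2r^{-3},\qquad|e^0(\bh)|^2=72\,r^{-8}.
\end{gathered}
\end{equation}
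By H\"older's inequality and the embedding $H^1\subset L^8$, on a bounded Lipschitz
domain we have
\begin{equation}\label{sob}
\int_{r>\delta}r^{-4}|\bu'|\leq C\delta^{-9/4}\|\bu'\|_{H^1}.
\end{equation}

\begin{lemma}\label{boundary}
On $\Gamma$ one has $\mu_1=\mu_2$ and $\nabla\mu_1=\nabla\mu_2$.
\end{lemma}
\begin{proof}
Let $z_0\in\Gamma$ and $\zeta=z_0-i\eps$, with $\eps>0$ small. Then
$r\geq c_0(\eps+|z-z_0|)$ on $N^+$ for some $c_0>0$. Let $\mc S$ be the space of
pairs $(\bu,0)$ where $\bu$ is the restriction to $N^+$ of a field in
$C_c^\infty(N,\cc^2)$. Extending by zero, we regard $\mc S$ as a subspace of both
$\mc X_1$ and $\mc X_2$. Fix a real $\chi\in C_c^\infty(N)$ equal to $1$ near $z_0$,
and put $X^\eps=(\chi\bh,0)\in\mc S$. The terms containing $\nabla\chi$ are bounded
uniformly in $\eps$. An integration by parts, \eqref{h} and \eqref{sob} therefore
give
\begin{equation}\label{residual}
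|\mc E_j(X^\eps,X')|\leq C\eps^{-9/4}\|X'\|,\qquad X'\in\mc X_j^0 .
\end{equation}

Let $\mc N_j$ be the kernel of $\mc E_j$ on $\mc X_j^0$. The linear map
$X\mapsto(\mc E_1(X,\cdot)|_{\mc N_1},\mc E_2(X,\cdot)|_{\mc N_2})$ on $\mc S$ has
finite rank. Fix a finite dimensional subspace of $\mc S$ which it sends
isomorphically onto its range, and let $Y^\eps$ be the element of this subspace with
the same image as $X^\eps$. By \eqref{residual},
$\|Y^\eps\|_{C^1}=\mc O(\eps^{-9/4})$.

The pair $X=X^\eps-Y^\eps$ is $\mc E_j$-orthogonal to $\mc N_j$ for $j=1,2$, and it
satisfies \eqref{residual} too. Lemma \ref{fredholm} gives $Y_j\in\mc X_j^0$ such
that $X+Y_j$ is a state of the $j$-th body and $\|Y_j\|=\mc O(\eps^{-9/4})$. By
hypothesis, some state of the second body has the same Cauchy data as $X+Y_1$. It
differs from $X+Y_2$ by an element of $\mc N_2$. Evaluating the tractions on $X$,
we obtain
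\[
\mc E_1(X+Y_1,X)=\mc E_2(X+Y_2,X).
\]
Now $\mc E_j(Y_j,X)$ and $\mc E_j(Y^\eps,Y^\eps)$ are $\mc O(\eps^{-9/2})$. So is
$\mc E_j(X^\eps,Y^\eps)$, because $\|\chi\bh\|_{W^{1,1}(N^+)}=\mc O(\eps^{-2})$.
Hence $(\mc E_1-\mc E_2)(X^\eps,X^\eps)=\mc O(\eps^{-9/2})$. Since
$\int_{N^+}|\bh|^2=\mc O(\eps^{-4})$, this says that
\begin{equation}\label{moment}
\int_{N^+}(\mu_1-\mu_2)\,\chi^2r^{-8}=\mc O(\eps^{-9/2}).
\end{equation}

If $\mu_1(z_0)\neq\mu_2(z_0)$, the integral has modulus at least $c\eps^{-6}$ for
some $c>0$. Thus $\mu_1=\mu_2$ on $\Gamma$. Suppose next that
$\nabla(\mu_1-\mu_2)(z_0)\neq0$. Near $z_0$, the zero set of $\mu_1-\mu_2$ is a $C^1$
arc containing $\Gamma$, so the two coincide there. Consequently $\mu_1-\mu_2$ has a
fixed sign in $N^+$ near $z_0$, and
$|\mu_1-\mu_2|\geq c\,\mathrm{dist}(\cdot,\Gamma)$. A disc about $z_0+i\eps$, of
radius a small multiple of $\eps$, then shows that the integral has modulus at least
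$c\eps^{-5}$. This contradicts \eqref{moment}.
\end{proof}

\subsection{Reduction to interior sources}
We attach the same small piece of absorbing material to both bodies. Let
$\tau(x_1)\geq0$ be a small tent function, chosen so that the non-empty open set
\[
O=\{x;\ \varphi(x_1)-\tau(x_1)<x_2<\varphi(x_1)\}
\]
has its closure in $N$. Then
$\til\Omega_j=\Omega_j\cup\{x\in N;\ x_2>\varphi(x_1)-\tau(x_1)\}$ is a connected
Lipschitz domain. Fix a $C^{1,1}$ extension of $\mu_1$; it is positive on
$\overline O$ if $\tau$ is small. On $O$ we define, for both values of $j$,
\[
\mu_j=\mu_1,\qquad\kappa_j=1,\qquad\gamma_j=0,\qquad q_j=i .
\]
By Lemma \ref{boundary}, the extended $\mu_2$ is also $C^{1,1}$. Section
\ref{sec:red} therefore provides systems $P_j=D-V_j$ with
$V_j\in L^\infty(\til\Omega_j)$. Let $\til{\mc E}_j$ be the form on $\til\Omega_j$,
and let $\til{\mc X}_j$ be the space of pairs whose displacement vanishes on
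$\Gamma_{D,j}\cup(\pl\til\Omega_j\cap N)$.

\begin{prop}\label{green}
The form $\til{\mc E}_j$ defines an isomorphism from $\til{\mc X}_j$ onto its dual.
For $f\in L^2_c(\til\Omega_j,\cc^4)$, let $X_j^f\in\til{\mc X}_j$ solve
$\til{\mc E}_j(X_j^f,\cdot)=\ell_f$, and let $R_jf$ be the function associated with
$X_j^f$ by Lemma \ref{reduction}. Then $R_j$ is a Green operator for $P_j$ on
$\til\Omega_j$, and $R_1f=R_2f$ on $O$ for all $f\in L^2_c(O)$.
\end{prop}
\begin{proof}
If $X=(\bu,p)$ is in the kernel, then
$0=\mathrm{Im}\,\til{\mc E}_j(X,\bar X)=-\int_O|\bu|^2$. So $\bu=0$ and
$p=\dv\bu=0$ on $O$. Lemmas \ref{reduction} and \ref{local}(iii) give $X=0$, and the
first claim follows from Lemma \ref{fredholm}.

By Lemmas \ref{reduction} and \ref{local}(i), $R_j$ is continuous and $P_jR_j=\Id$.
If $U\in H^1_c$ and $f=P_jU$, the pair corresponding to $U$ has compact support and
solves the equation defining $X_j^f$. Hence $R_jf=U$.

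Now let $f\in L^2_c(O)$, so that $\ell_f$ does not depend on $j$. The restriction of
$X_1^f$ to $\Omega_1$ is a state, since elements of $\mc X_1^0$ extend by zero to
elements of $\til{\mc X}_1$. Its displacement on $\Gamma$ is supported in
$\Gamma\cap\overline O$. Choose a state of the second body with the same Cauchy data,
and extend it by $X_1^f$ on $O$. The displacements agree on $\Gamma$, so we obtain an
element $X$ of $\til{\mc X}_2$.

We check that $\til{\mc E}_2(X,X')=\ell_f(X')$ for all $X'\in\til{\mc X}_2$. For
$X'=(0,p')$ this is a pointwise equation, which holds on $\Omega_2$ and on $O$. For
$X'=(\bu',0)$, take $\chi\in C_c^\infty(N)$ equal to $1$ near $\overline O$. Both
sides vanish on $(1-\chi)X'$, which is zero on $O$ and restricts to an element of
$\mc X_2^0$. The equality of the tractions extends by density to $\chi\bu'$, and
gives
\[
\til{\mc E}_2(X,\chi X')=\til{\mc E}_1(X_1^f,\chi X')=\ell_f(\chi X').
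\]
Thus $X=X_2^f$. In particular $X_1^f=X_2^f$ on $O$, whence $R_1f=R_2f$ on $O$.
\end{proof}

\subsection{Removing the gauge}
Let $M$ be the connected component of $\til\Omega_1\cap\til\Omega_2$ which contains
$O$. By restriction, $R_1$ and $R_2$ are Green operators on $M$, and Theorem
\ref{firstorder} gives $F,G$ satisfying \eqref{gauge}.

\begin{prop}\label{rigid}
On $M$ one has $F=G=\Id$ and
$(\mu_1,\kappa_1,\gamma_1,q_1)=(\mu_2,\kappa_2,\gamma_2,q_2)$.
\end{prop}
\begin{proof}
Consider the vector valued function
\[
g=\big(F-\Id,\ \overline{G-\Id},\ \mu_2-\mu_1\big)\in H^1_\loc(M),
\]
which vanishes on $O$. We claim that $|\dbar g|\leq C|g|$ almost everywhere on each
compact subset of $M$. It is enough to work in $M\cap\Omega_1\cap\Omega_2$.

By \eqref{gauge}, $Q_2^+-Q_1^+=(F-\Id)Q_1^+-Q_2^+(G-\Id)$. In view of \eqref{AQ},
the upper right entry and the two diagonal entries of this identity give
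\begin{equation}\label{entries}
|\alpha_2-\alpha_1|+|\beta_2\nabla\mu_2-\beta_1\nabla\mu_1|\leq C|g| .
\end{equation}
From \eqref{alphabeta},
\begin{align*}
\beta_j&=\alpha_j-\frac1{\mu_j}=-\frac1{2\mu_j(1+\kappa_j\mu_j)}
&&\text{if }\gamma_j=0,\\
\beta_j&=-\alpha_j=-\frac1{2(\mu_j+\gamma_j)}&&\text{if }\kappa_j=0 .
\end{align*}
In both cases $|\beta_2-\beta_1|\leq C|g|$, and $|\beta_2|$ is bounded below by a
positive constant. So \eqref{entries} yields $|\nabla(\mu_2-\mu_1)|\leq C|g|$.

The blocks $A_j,B_j$ are polynomials in $\alpha_j,\beta_j,\nabla\mu_j$ and do not
contain $s_j$. Hence $|A_2-A_1|+|B_2-B_1|\leq C|g|$, and the first two equations of
\eqref{gauge} give $|\dbar F|+|\pl G|\leq C|g|$. This proves the claim.

By Lemma \ref{local}(iii), $g=0$ on $M$. Then $\mu_1=\mu_2$, and $V_1=V_2$ by
\eqref{gauge}. From \eqref{AQ} we get $\alpha_1=\alpha_2$, $\beta_1=\beta_2$ and
$s_1=s_2$. These determine $\kappa$ and $\gamma$ by \eqref{alphabeta}, and
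$q=4(\mu_{z\bar z}-s)$.
\end{proof}

\subsection{Identifying the domain}
It remains to show that $M$ is all of $\til\Omega_j$. We combine approximation with
singular solutions, following the method of Isakov \cite{Is}.

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $M\neq\til\Omega_2$. As $\til\Omega_2$ is connected, there is a point
$z_0\in\pl M\cap\til\Omega_2$. It must lie on $\pl\til\Omega_1$, and so outside $N$.
Take a small rectangle $\Pi\Subset\til\Omega_2\setminus\overline O$ centred at $z_0$,
suitably rotated, in which $\Pi^+=\Pi\cap\til\Omega_1$ is the region above a Lipschitz
graph. The set $\Pi^+$ is connected and meets $M$, so $\Pi^+\subset M$.

Let $\chi\in C_c^\infty(\Pi)$ equal $1$ near $z_0$, and write $\|X\|_\Sigma$ for the
$H^1\times L^2$ norm over a set $\Sigma$. For $X=X_1^f$ with $f\in C_c^\infty(O)$,
and for $X'\in\til{\mc X}_1$, we have $\til{\mc E}_1(X,\chi X')=0$. Thus
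\[
\til{\mc E}_1(\chi X,X')=\til{\mc E}_1(\chi X,X')-\til{\mc E}_1(X,\chi X'),
\]
and every term on the right contains $\nabla\chi$. Since $\chi X\in\til{\mc X}_1$,
Proposition \ref{green} gives
\begin{equation}\label{cacc}
\|\chi X\|_{\Pi^+}\leq C\|X\|_{\Pi^+\cap\,\supp\nabla\chi}.
\end{equation}

By Theorem \ref{firstorder} and Proposition \ref{rigid}, $X_1^f=X_2^f$ on $M$, so
\eqref{cacc} holds for $X_2^f$ as well. It then holds, with the same constant, for
every solution $X$ of the second homogeneous system in a neighbourhood of
$\overline{\Pi^+}$. Indeed, choose a closed Jordan region
$K\subset\til\Omega_2\setminus\overline O$ inside this neighbourhood, with
$\overline{\Pi^+}$ in its interior. Lemma \ref{runge} for $P_2$ on $\til\Omega_2$,
together with Lemmas \ref{local}(i) and \ref{reduction}, shows that $X$ is a limit of
pairs $X_2^f$ in the norm $\|\cdot\|_{\Pi^+}$.

Now place $\zeta$ at distance $\eps$ below $z_0$, in the coordinates of $\Pi$, so
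that $r\geq c_0(\eps+|z-z_0|)$ on $\Pi^+$. Define $Y\in\til{\mc X}_2$ by
\[
\til{\mc E}_2(Y,X')=\int_{\til\Omega_2\cap\{r>c_0\eps/2\}}
\big(2e^0(\bh)\nabla\mu_2+q_2\bh\big)\cdot\bu',\qquad X'\in\til{\mc X}_2 .
\]
By \eqref{sob}, $\|Y\|=\mc O(\eps^{-9/4})$. By \eqref{h}, $X=(\bh,0)+Y$ solves the
second homogeneous system near $\overline{\Pi^+}$. For this $X$, the right side of
\eqref{cacc} is $\mc O(\eps^{-9/4})$, while the left side is at least
$c\eps^{-3}-C\eps^{-9/4}$. This is impossible for small $\eps$.

Hence $M=\til\Omega_2$, and by symmetry $M=\til\Omega_1$. So $\Omega_1=\Omega_2$, and
Proposition \ref{rigid} gives the equality of the coefficients.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The fourth order case}\label{sec:plate}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We view the deflection of a plate as the stream function of an incompressible
displacement. Two standard facts on a bounded connected Lipschitz domain will be
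used \cite[Ch.~IV]{BF}. First, the divergence maps $H^1_0$ onto the $L^2$ functions
of mean zero. Second, an element of $H^{-1}$ which annihilates all divergence free
test fields is the gradient of an $L^2$ function.

\begin{proof}[Proof of Theorem \ref{plate}]
Choose an open set $N$ with $N\cap\pl\Omega=\Gamma$, let
$\Gamma_{D,j}=\pl\Omega\setminus\Gamma$, and put
\[
\mu_j=\tfrac12d_j(1-\nu_j),\qquad\gamma_j=\tfrac12d_j(1+\nu_j),\qquad
\kappa_j=q_j=0 .
\]
For $\bu=\nabla^\perp w$ and $\bu'=\nabla^\perp w'$ we have $\dv\bu=0$,
$\rot\bu=\Delta w$ and
$e^0(\bu):e^0(\bu')=\nabla^2w:\nabla^2w'-\frac12\Delta w\,\Delta w'$. Therefore
\begin{equation}\label{plateform}
\mc E_j\big((\nabla^\perp w,p),(\nabla^\perp w',p')\big)=\int_\Omega
d_j\big((1-\nu_j)\nabla^2w:\nabla^2w'+\nu_j\Delta w\,\Delta w'\big).
\end{equation}
This form is coercive on $H_0^2$, since $\|\nabla^2w\|_{L^2}=\|\Delta w\|_{L^2}$
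there. By Theorem \ref{general} and symmetry, it suffices to prove
$\mc C_1\subset\mc C_2$, and we may restrict to real states.

Call $w\in H^2(\Omega)$ admissible if $(w,\nabla w)|_{\pl\Omega}$ has compact support
in $\Gamma$. A divergence free $H^1$ field whose trace has compact support in $\Gamma$
equals $\nabla^\perp w$ for an admissible $w$. Indeed a stream function exists because
$\Omega$ is simply connected. It is constant on the complement in $\pl\Omega$ of a
compact subarc of $\Gamma$, and we subtract this constant.

Let $X_1=(\nabla^\perp w_1,p_1)$ be a state of the first system, with $w_1$
admissible. By \eqref{plateform}, $w_1$ solves the first plate equation. Let $w_2$
solve the second one, with $w_2-w_1\in H_0^2$. A divergence free test field has a
compactly supported stream function. So there is $p_2\in L^2$, unique up to a
constant, for which $X_2=(\nabla^\perp w_2,p_2)$ is a state of the second system. The
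two states have the same displacement on $\Gamma$.

Let $\bu'\in C_c^\infty(N,\rr^2)$ satisfy $\int_\Omega\dv\bu'=0$. Modulo $H_0^1$ it
is divergence free, hence equal to $\nabla^\perp w'$ with $w'$ admissible. By
\eqref{plateform},
\[
t_{X_j}(\bu')=\tfrac14\big(\mc Q_j(w_1+w')-\mc Q_j(w_1-w')\big),
\]
which does not depend on $j$. Thus $t_{X_1}-t_{X_2}$ is a constant multiple of the
functional $\bu'\mapsto\int_\Omega\dv\bu'$. Adding this constant to $p_2$ makes the
tractions equal, and so $\mc C_1\subset\mc C_2$.

Theorem \ref{general} now gives $\mu_1=\mu_2$ and $\gamma_1=\gamma_2$. Since
$d_j=\mu_j+\gamma_j>0$ and $d_j\nu_j=\gamma_j-\mu_j$, the theorem follows.
\end{proof}

\end{document}
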